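# Stability of diffusive behaviour for random walks in random environment in dimensions $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a random walk in a uniformly elliptic i.i.d. environment of small variance on $\mathbb Z^d$, $d\ge3$, is transient and satisfies a quenched invariance principle. The environment seen from the walker has an invariant law equivalent to the static one. We assume no isotropy, reflection symmetry, balance or ballisticity. These results follow from a stability theorem valid at any disorder strength: the laws that have an invariant density with sufficiently many moments form an open set, and all of them have the stated properties.

## 1. Introduction

### The model

Fix $d\ge3$ and $\kappa\in(0,1/2d]$. Let $\Delta$ be the set of probability vectors on $\{\pm e_1,\dots,\pm e_d\}$ with all entries at least $\kappa$. Let $\mathcal M$ be the compact space of probability measures on $\Delta$, with the weak topology.

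For $\mu\in\mathcal M$, the environment $\omega\in\Omega=\Delta^{\mathbb Z^d}$ has law $\mathbb P=\mu^{\otimes\mathbb Z^d}$. Under the quenched law $P^\omega$, the walk $(X_n)$ starts at $0$ and has transition probabilities $\omega(x,x+e)=\omega_x(e)$. The annealed law is $\mathbb P\otimes P^\omega$.

We identify a function $\varphi$ on $\Omega$ with the stationary field $\varphi(x)=\varphi(\tau_x\omega)$, where $\tau_x$ is the shift. The local drift is $D=\sum_e e\,\omega_0(e)$. An *invariant density* is a function $\pi\ge0$ on $\Omega$ such that
$$\mathbb E\pi=1,\qquad \pi(y)=\sum_x\pi(x)\omega(x,y)\quad\text{a.s.}$$
Equivalently, $\mathbb Q=\pi\mathbb P$ is an invariant probability for the chain $(\tau_{X_n}\omega)$.

### Previous results

In one dimension, arbitrarily weak disorder destroys diffusion. Bolthausen and Goldsheid [BG], extending Sinai's theorem, showed that a recurrent walk in an i.i.d. environment on a strip moves on the scale $(\log n)^2$, unless the law is supported on an explicit algebraic surface. For $d\ge3$, diffusion is expected to survive all weak disorder. This was known only under structural assumptions.

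* **Symmetric laws.** Bricmont and Kupiainen [BK] proved diffusivity for small perturbations of simple random walk whose law is invariant under lattice isometries. Under such isotropy, Sznitman and Zeitouni [SZ] treated diffusions, Fehrman [F] constructed their invariant measure, and Bolthausen and Zeitouni [BZ] treated exit laws. Baur and Bolthausen [BB] obtained exit laws and transience assuming only invariance under coordinate reflections. Baur [Ba] proved an invariance principle assuming this invariance together with balance in one direction. All these works rely on renormalization, with the symmetry forcing the mean drift to vanish at every scale.
* **Ballistic laws.** Sznitman [Sz] proved ballisticity at weak disorder when the mean drift exceeds a suitable power of the disorder. Under ballisticity conditions, the quenched invariance principle is known [BeZ, RS2], as is an invariant density for $d\ge4$ [BCR].
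* **Special structures.** Invariance principles hold for balanced laws, that is, $\omega_0(e)=\omega_0(-e)$ [La], and for certain walks with a high-dimensional simple random walk component [BSZ]. For Dirichlet laws, Sabot [Sa] proved transience and characterized the existence of an invariant density.

Holmes and Salisbury [HS] report that in October 2026 OpenAI announced proofs that the velocity is deterministic and that directional transience implies ballisticity. Those statements overlap with the law of large numbers and part of (d) below. We do not use them. They do not give transience, an invariant density or a limit theorem at zero speed.

### Results

**Theorem 1.** *There is $\varepsilon=\varepsilon(d,\kappa)>0$ such that every $\mu\in\mathcal M$ with $\sum_e\operatorname{Var}\omega_0(e)\le\varepsilon$ has the following properties.*

**(a)** *There is a unique invariant density $\pi$. For every $\alpha<d$ and $s>0$, $\ \mathbb P(|\log\pi|\ge s)\le C_\alpha e^{-s^\alpha}$.*

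**(b)** *The walk is a.s. transient. Its quenched Green function at the origin has moments of all orders.*

**(c)** *Almost surely $X_n/n\to v:=\mathbb E[\pi D]$. For $\mathbb P$-a.e. $\omega$, the process $(X_{\lfloor nt\rfloor}-ntv)/\sqrt n$ converges in law under $P^\omega$ to a Brownian motion with a deterministic, positive definite covariance matrix.*

**(d)** *Let $\ell$ be a unit vector. If $v\cdot\ell=0$, then $X_n\cdot\ell$ is a.s. unbounded above and below. If $v\cdot\ell>0$, then Sznitman's condition $(T)$ holds in direction $\ell$.*

Condition $(T)$ says that, for all $\ell'$ near $\ell$ and all $a>0$, the annealed probability of leaving the slab $\{-ar<x\cdot\ell'<r\}$ through its back side decays exponentially in $r$. Since only the variance is assumed small, Theorem 1 also covers dilute strong impurities.

Call $\mu$ **regular** if it has an invariant density with $\mathbb E[\pi^{50d}+\pi^{-50d}]<\infty$. Theorem 1 follows from the next result, which has no smallness assumption.

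**Theorem 2.** *The regular laws form an open subset of $\mathcal M$, on which $v$ is continuous. Every regular law satisfies* (a)–(d).

**Corollary 3.**

(i) *Every balanced law in $\mathcal M$ has a neighbourhood in $\mathcal M$ on which* (a)–(d) *hold.*

(ii) *There is $\varepsilon'=\varepsilon'(d)>0$ with the following property. Let $\xi$ be any random vector with $\sum_e\xi(e)=0$ and $|\xi(e)|\le\varepsilon'$. Then, for some $h\in[-\varepsilon',\varepsilon']^d$, the i.i.d. environment with $\omega_0(e)=\frac1{2d}+\xi(e)+h\cdot e$ satisfies* (a)–(d) *with $v=0$.*

Part (ii) produces diffusive walks of zero speed from disorder of arbitrary shape. We do not treat $d=2$, and we do not know whether every law in $\mathcal M$ is regular.

### Method

There is no renormalization, and the effective drift never has to be located.

By Talagrand's inequality, all but a very small set of environments are close, in the convex sense, to environments with a well-behaved invariant measure. Averaging those measures gives a measure that is invariant for the given environment up to a square-summable error in the flux. In $d\ge3$, isoperimetry shows that such an error changes the invariant measure only by a bounded factor. Thus a weak bound that holds with probability $3/4$ improves itself to a superpolynomial tail bound, and a continuity argument gives openness.

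The level-set computation is a discrete form of Talenti's method [Tl]. The use of variance inequalities for correctors follows Naddaf–Spencer and Gloria–Otto [GO]. Lemma 4 is a version of Kozlov's argument [Ko].

### Results used from the literature

**(I) Talagrand's convex distance inequality** [Ta, Theorem 4.1.1]. Let $\mathcal A,\mathcal B$ be events in a finite product of probability spaces. Suppose that $\sum_z\nu(\omega'_z\ne\omega_z)^2\ge t^2$ for every $\omega\in\mathcal B$ and every finitely supported probability $\nu(d\omega')$ on $\mathcal A$. Then $P(\mathcal A)P(\mathcal B)\le e^{-t^2/4}$.

**(II) The Efron–Stein moment inequality** [BBLM, Theorem 2]. Let $Z$ be a function of finitely many independent variables. Suppose that changing coordinate $z$ of $\omega$ changes $Z(\omega)$ by at most $a_z(\omega)$. Then $\|Z-EZ\|_q\le C_q\|(\sum_z a_z^2)^{1/2}\|_q$ for $q\ge2$.

**(III) A criterion for the quenched invariance principle** [RS1, Theorem 2], based on work of Maxwell–Woodroofe and Derriennic–Lin. Suppose $\mathbb Q$ is invariant and ergodic for $(\tau_{X_n}\omega)$, and $\|E^\omega X_n-nv\|_{L^2(\mathbb Q)}=O(n^\gamma)$ for some $\gamma<1/2$. Then the quenched invariance principle holds $\mathbb Q$-a.s. Its deterministic covariance satisfies
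$$\ell\cdot\Sigma\ell=\lim_{\lambda\to0}\mathbb E_{\mathbb Q}\operatorname{Var}^\omega\big(\ell\cdot X_1+\chi_\lambda(X_1)\big),$$
where $\chi_\lambda$ is the resolvent corrector defined in Section 6.

**(IV) Equivalence of ballisticity conditions** [BDR, GR]. For uniformly elliptic i.i.d. environments in $d\ge2$, superpolynomial decay of the slab probabilities in the definition of $(T)$ implies $(T)$.

## 2. Approximate invariant densities

For $z\in\mathbb Z^d$, let $|z|$ be the $\ell^1$ norm and $\langle z\rangle=\max(1,|z|)$. Set
$$\Pi\varphi(x)=\sum_y\omega(x,y)\varphi(y),\qquad \Pi^*m(y)=\sum_xm(x)\omega(x,y),$$
and $L=\Pi-I$, $L^*=\Pi^*-I$. For $0<\lambda\le1$ define
$$G_\lambda=(\lambda-L)^{-1}=\sum_{n\ge0}(1+\lambda)^{-n-1}\Pi^n,\qquad \pi_\lambda(y)=\lambda\sum_xG_\lambda(x,y).$$

We have $G_\lambda(x,y)\le\lambda^{-1}(1+\lambda)^{-|x-y|}$. The series for $\pi_\lambda$ converges uniformly in $\omega$ and locally uniformly in $\lambda$. Hence $\pi_\lambda$ is jointly continuous on $\Omega\times(0,1]$. Stationarity and $\lambda\sum_yG_\lambda(0,y)=1$ give $\mathbb E\pi_\lambda=1$. Moreover,
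$$(\lambda-L^*)\pi_\lambda=\lambda,\qquad \pi_\lambda\ge\lambda/2,\qquad \pi_\lambda(y)\ge\tfrac\kappa2\,\pi_\lambda(x)\ \text{ if }|x-y|=1.\tag{1}$$

Let $\eta\in(0,1/20]$. Unless stated otherwise, $\eta=1/20$. For a positive function $m$ on $\mathbb Z^d$, put
$$Y(m)=\sup_z\,\langle z\rangle^{-\eta}\max\Big(\frac{m(z)}{m(0)},\frac{m(0)}{m(z)}\Big),\qquad W(m)=\sup_z\,\langle z\rangle^{-\eta}\max\Big(m(z),\frac1{m(z)}\Big).$$
Then $1\le Y\le W^2$. For stationary $m$,
$$\mathbb E\,W(m)^p\le C_{p,\eta}\,\mathbb E[m(0)^p+m(0)^{-p}]\qquad\text{if }p\eta>d.\tag{2}$$
The supremum defining $Y(\pi_\lambda)$ can be restricted to a deterministic finite set, locally uniformly in $\lambda$. So $Y(\pi_\lambda)$ is also continuous on $\Omega\times(0,1]$.

**Lemma 4.** *Let $(\omega,h)$ be jointly stationary, with $\mathbb E|h(0)|<\infty$ and $(\lambda-L^*)h=0$. If $\lambda>0$, then $h=0$. If $\lambda=0$ and $\pi$ is a positive invariant density, then $h/\pi$ is a.s. constant on $\mathbb Z^d$.*

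*Proof.* We have $(1+\lambda)h^+\le\Pi^*h^+$, while stationarity gives $\mathbb E\,\Pi^*h^+(0)=\mathbb Eh^+(0)$. If $\lambda>0$, this forces $h^+=0$, and likewise $h^-=0$.

If $\lambda=0$, it forces $h^+=\Pi^*h^+$. By ellipticity, $h$ is then either positive everywhere or positive nowhere. Apply this to $h-a\pi$ for all rational $a$. ∎

Since $\mathbb P$ is ergodic under shifts, a regular law has exactly one invariant density. We also denote it by $\pi_0$.

**Lemma 5.** *Let $\mu$ be regular. Then $\mathbb Q$ is ergodic for $(\tau_{X_n}\omega)$, and $\pi_\lambda\to\pi$ in probability as $\lambda\to0$. The family $\{Y(\pi_\lambda):0\le\lambda\le1\}$ is tight.*

*Proof.* The adjoint of $\Pi$ on $L^2(\mathbb Q)$ is the Markov operator $\Pi^\dagger\varphi=\pi^{-1}\Pi^*(\pi\varphi)$, which preserves $\mathbb Q$. By Lemma 4, its only fixed vectors are constants. A Hilbert space contraction and its adjoint have the same fixed vectors, so $\mathbb Q$ is ergodic.

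Let $R_\lambda=\lambda(1+\lambda-\Pi^\dagger)^{-1}$. Then $\pi_\lambda=\pi R_\lambda(1/\pi)$. The mean ergodic theorem gives $R_\lambda(1/\pi)\to1$ in $L^2(\mathbb Q)$.

For $|p|\ge1$, the Cauchy–Schwarz and Jensen inequalities give
$$(\mathbb E\pi_\lambda^p)^2\le\mathbb E\pi^{2p-1}\;\mathbb E_{\mathbb Q}\big(R_\lambda(1/\pi)\big)^{2p}\le\mathbb E\pi^{2p-1}\;\mathbb E\pi^{1-2p}.$$
Take $p=\pm21d$ and apply (2). ∎

**Lemma 6.** *Let $\mu_n\to\mu$ and $\lambda_n\to\lambda$ in $[0,1]$. For each $n$, let $(\omega,m_n)$ be jointly stationary, with $\omega\sim\mu_n^{\otimes\mathbb Z^d}$ and*
$$m_n>0,\qquad \mathbb Em_n(0)=1,\qquad(\lambda_n-L^*)m_n=\lambda_n.$$
*Assume $\mathbb Em_n(0)^p\le C_p$ for all $n$ and all $|p|\ge1$. Then, along a subsequence, $(\omega,m_n,Y(m_n))$ converges in law to $(\omega,m,Y(m))$, where $\omega\sim\mu^{\otimes\mathbb Z^d}$ and:*

* *if $\lambda>0$, then $m=\pi_\lambda$;*
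* *if $\lambda=0$, then $\pi=\mathbb E[m(0)\mid\omega]$ is an invariant density, $\mathbb E\pi^p\le C_p$ for $|p|\ge1$, and $m/\pi$ is constant on $\mathbb Z^d$.*

*Proof.* The moment bounds give tightness in $\Omega\times(0,\infty)^{\mathbb Z^d}$. Stationarity, the mean, the moment bounds and the equation pass to any subsequential limit.

The probability that some term with $|z|>r$ in the definition of $Y$ exceeds $1$ is at most $C'_p\sum_{|z|>r}\langle z\rangle^{-p\eta}$. This holds for every $m_n$ and for $m$, and tends to $0$ as $r\to\infty$ when $p\eta>d$. Hence $Y$ converges jointly with the fields.

The two conclusions follow from Lemma 4, applied to $m-\pi_\lambda$ or to $m$, and from Jensen's inequality. ∎

## 3. A deterministic comparison

For finite $S\subset\mathbb Z^d$, let $\partial S$ be the set of neighbouring pairs $(x,y)$ with $x\in S$ and $y\notin S$. The isoperimetric inequality gives $|\partial S|\ge|S|^{1-1/d}$. For every function $h$,
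$$\sum_S(\lambda-L^*)h=\lambda\sum_Sh+\sum_{(x,y)\in\partial S}\big[h(x)\omega(x,y)-h(y)\omega(y,x)\big].\tag{3}$$
In particular, if $S$ is a finite connected component of $\{h>0\}$, then
$$\sum_S(\lambda-L^*)h\ \ge\ \kappa\sum_{(x,y)\in\partial S}\big(|h(x)|+|h(y)|\big).\tag{4}$$

Given $g:\mathbb Z^d\to\mathbb R$ and $a<g(0)$, let $S_a$ be the component of $0$ in $\{g>a\}$, and put
$$A(a)=\sum_{(x,y)\in\partial S_a}(g(x)-g(y)).$$
If $(x,y)\in\partial S_a$, then $g(y)\le a<g(x)$. Hence, for each pair with $g(x)>g(y)$,
$$\int\frac{\mathbf 1\{(x,y)\in\partial S_a\}}{g(x)-g(y)}\,da\le1.\tag{5}$$

**Lemma 7.** *Let $0\le\beta<1-2/d$. Suppose that $1\le N\le|S_a|<\infty$ for all $a$ in an interval $I\subset(-\infty,g(0))$. Then*
$$\int_I\frac{|S_a|^\beta}{A(a)}\,da\le C_{d,\beta}\,N^{-(1-2/d-\beta)}.$$

*Proof.* Let $\gamma=2-2/d-\beta>1$. Isoperimetry and Cauchy–Schwarz give
$$\frac{|S_a|^\beta}{A(a)}\le|S_a|^{-\gamma}\frac{|\partial S_a|^2}{A(a)}\le|S_a|^{-\gamma}\sum_{(x,y)\in\partial S_a}\frac1{g(x)-g(y)}.$$
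The sets $S_a$ are finite and nested. Enumerate their union as $x_1,x_2,\dots$ so that each $S_a$ is an initial segment. If $x_j\in S_a$, then $|S_a|\ge\max(j,N)$. By (5), the integral is at most $2d\sum_j\max(j,N)^{-\gamma}\le CN^{1-\gamma}$. ∎

The following is the key estimate. The environment $\omega$ in it is arbitrary.

**Proposition 8.** *Let $0<\eta\le1/20$, $\alpha=d(1-4\eta)$, $\lambda\in(0,1]$ and $\omega\in\Omega$. Let $\nu$ be a finitely supported probability on environments $\omega'$ that differ from $\omega$ at finitely many sites and satisfy $Y(\pi_\lambda^{\omega'})\le K$. Put*
$$\rho(z)=\nu(\omega'_z\ne\omega_z),\qquad H=\Big(\int\frac{\nu(d\omega')}{\pi_\lambda^{\omega'}(0)}\Big)^{-1}.$$
*Then, with $C=C(d,\kappa,\eta)$,*
$$\Big|\log\frac{\pi_\lambda^\omega(0)}H\Big|^\alpha\le CK^4\sum_z\rho(z)^2.$$

*Proof.* Define
$$m(z)=H\int\frac{\pi_\lambda^{\omega'}(z)}{\pi_\lambda^{\omega'}(0)}\,\nu(d\omega').$$
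This is a convex combination of the functions $\pi_\lambda^{\omega'}$. It satisfies $m(0)=H$ and $m(z)\ge HK^{-1}\langle z\rangle^{-\eta}$.

Choose $\sigma\in\{\pm1\}$ so that $g=\sigma\log(\pi_\lambda^\omega/m)$ has $s:=g(0)\ge0$. We may assume $s>0$. By (1), $g$ changes by at most $C_0=2\log(2/\kappa)$ across an edge. Also $g(z)\to0$ as $|z|\to\infty$, because $\pi_\lambda$ is uniformly continuous and bounded below on $\Omega$, and the environments differ at only finitely many sites.

Fix $a\in(0,s)$. Then $S=S_a$ is finite; write $n=|S|$. Since $S$ is connected and contains $0$, both endpoints of every pair in $\partial S$ have norm at most $n$. We estimate the flux out of $S$ of
$$h=\sigma\big(e^{-\sigma a}\pi_\lambda^\omega-m\big)=\sigma m\,\big(e^{\sigma(g-a)}-1\big).$$

*Lower bound.* The function $h$ has the sign of $g-a$. At the endpoints of pairs in $\partial S$ we have $|g-a|\le C_0$, so $|h|\ge e^{-C_0}m|g-a|$ there. By (4),
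$$\sum_S(\lambda-L_\omega^*)h\ \ge\ cHK^{-1}n^{-\eta}A(a).\tag{6}$$

*Upper bound.* Apply (3) to $\pi_\lambda^{\omega'}$, once with $\omega$ and once with $\omega'$, and subtract. By (1),
$$\Big|\sum_S(\lambda-L_\omega^*)\pi_\lambda^{\omega'}-\lambda n\Big|\le Kn^\eta\,\pi_\lambda^{\omega'}(0)\sum_{(x,y)\in\partial S}\big(\mathbf 1_{\omega_x\ne\omega'_x}+\mathbf 1_{\omega_y\ne\omega'_y}\big).$$
Average this with the weights that define $m$. Since $\sigma(e^{-\sigma a}-1)\lambda n\le0$ for either sign $\sigma$, we obtain
$$\sum_S(\lambda-L_\omega^*)h\ \le\ HKn^\eta\sum_{(x,y)\in\partial S}(\rho(x)+\rho(y)).\tag{7}$$

*Integration over levels.* Put
$$\Theta(a)=\sum_{(x,y)\in\partial S_a}\frac{(\rho(x)+\rho(y))^2}{g(x)-g(y)}.$$
By (5), $\int_0^s\Theta(a)\,da\le8d\sum_z\rho(z)^2$. By (6), (7) and Cauchy–Schwarz, $A(a)\le CK^2n^{2\eta}\sqrt{A(a)\Theta(a)}$. Equivalently,
$$1\le CK^2\Big(\frac{|S_a|^{4\eta}}{A(a)}\Big)^{1/2}\Theta(a)^{1/2}.\tag{8}$$

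For $a<s/2$, the set $S_a$ contains the ball of radius $s/(2C_0)$ about $0$. This ball has $N\ge\max(1,cs^d)$ points. Lemma 7 applies with $\beta=4\eta$, because $4\eta\le1/5<1-2/d$. Integrating (8) over $(0,s/2)$ and using Cauchy–Schwarz gives
$$s^2\le CK^4\,s^{-(d-2-4d\eta)}\sum_z\rho(z)^2,$$
which is the claim. ∎

## 4. Concentration and openness

**Proposition 9.** *Let $0<\eta\le1/20$, $\mu\in\mathcal M$ and $\lambda\in(0,1]$. If $\mathbb P(Y(\pi_\lambda)\le K)\ge3/4$, then*
$$\mathbb P(|\log\pi_\lambda|\ge s)\le C\exp\big(-cs^{d(1-4\eta)}\big)\qquad(s>0).$$
*The constants depend only on $d,\kappa,\eta,K$. In particular, they do not depend on $\mu$ or $\lambda$.*

*Proof.* Let $\alpha=d(1-4\eta)$, and let $\theta$ be a median of $\pi_\lambda(0)$. Consider the closed sets
$$\mathcal A=\{Y(\pi_\lambda)\le K,\ \pi_\lambda(0)\le\theta\},\qquad\mathcal B=\{\pi_\lambda(0)\ge\theta e^s\}.$$
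We have $\mathbb P(\mathcal A)\ge1/4$.

Fix a finite box $\Lambda$ and the environment outside it. If $\omega\in\mathcal B$ and $\nu$ is supported in $\mathcal A$, then $H\le\theta$. Proposition 8 therefore gives $\sum_z\rho(z)^2\ge4cs^\alpha$ for some $c=c(d,\kappa,\eta,K)>0$. By (I),
$$\mathbb P(\mathcal A\mid\omega_{\Lambda^c})\,\mathbb P(\mathcal B\mid\omega_{\Lambda^c})\le e^{-cs^\alpha}.$$

Let $\Lambda\uparrow\mathbb Z^d$. By backward martingale convergence and Kolmogorov's zero–one law, the left side tends to $\mathbb P(\mathcal A)\mathbb P(\mathcal B)$. The same argument applies to the lower tail, so
$$\mathbb P\big(|\log(\pi_\lambda/\theta)|\ge s\big)\le8e^{-cs^\alpha}.$$

Finally, $\mathbb E\pi_\lambda=1$ gives $\theta\le2$. Since $\alpha>1$, the last display gives $1=\mathbb E\pi_\lambda\le C\theta$. Thus $|\log\theta|\le C$, and the claim follows. ∎

**Proof of openness and continuity in Theorem 2.** Let $\mu$ be regular and $\mu_n\to\mu$. By Lemma 5 and the boundedness of $Y(\pi_1)$, we can choose $K$ such that $Y(\pi_1)\le K$ on $\Omega$ and
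$$\mathbb P_\mu(Y(\pi_\lambda)>K)\le1/8\qquad\text{for all }\lambda\in[0,1].$$
Let $\psi:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,K]$ and equal to $1$ on $[2K,\infty)$. The function
$$\Phi_n(\lambda)=\mathbb E_{\mu_n}\psi(Y(\pi_\lambda))$$
is continuous on $(0,1]$, and $\Phi_n(1)=0$.

We claim that, for all large $n$, $\Phi_n<1/4$ on the whole of $(0,1]$. Otherwise the intermediate value theorem gives, along a subsequence, $\lambda_n\to\lambda\in[0,1]$ with $\Phi_n(\lambda_n)=1/4$. Then $\mathbb P_{\mu_n}(Y(\pi_{\lambda_n})\le2K)\ge3/4$. Proposition 9 bounds every positive and negative moment of $\pi_{\lambda_n}$, uniformly in $n$.

By Lemma 6, along a further subsequence, the law of $Y(\pi_{\lambda_n})$ under $\mathbb P_{\mu_n}$ converges to that of $Y(\pi_\lambda)$ under $\mathbb P_\mu$. When $\lambda=0$, we use here that $Y$ is unchanged when its argument is multiplied by a constant. Hence
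$$1/4=\mathbb E_\mu\psi(Y(\pi_\lambda))\le1/8.$$
This contradiction proves the claim.

Proposition 9 now bounds all moments of $\pi_\lambda$ under $\mathbb P_{\mu_n}$, uniformly in $\lambda$ and in large $n$. For fixed large $n$, apply Lemma 6 with $\lambda\to0$. This shows that $\mu_n$ is regular, with a density $\pi^{(n)}$ whose moments are bounded uniformly in $n$.

Apply Lemma 6 once more, with $m_n=\pi^{(n)}$. By uniqueness, every subsequential limit satisfies $\mathbb E[m(0)\mid\omega]=\pi$. Uniform integrability gives $v(\mu_n)\to\mathbb E[m(0)D]=v(\mu)$. ∎

## 5. Tails and transience

In Sections 5–7, $\mu$ is a fixed regular law, and constants may depend on it.

**Proof of (a).** Uniqueness was noted after Lemma 4. Lemma 5 and Proposition 9 bound all positive and negative moments of $\pi_\lambda$, uniformly in $\lambda$. By (2), the family $Y(\pi_\lambda)$ is therefore tight for every $\eta\in(0,1/20]$. Apply Proposition 9 with $d(1-4\eta)>\alpha$, and let $\lambda\to0$. ∎

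Return to $\eta=1/20$ and write $W=W(\pi)$. By (a) and (2), $W$ has moments of all orders.

**Lemma 10.** *Almost surely, for all $\lambda\in(0,1]$ and $z\in\mathbb Z^d$,*
$$G_\lambda(0,z)\le CW^2\langle z\rangle^{-1/5}.\tag{9}$$

*Proof.* Let $g=G_\lambda(0,\cdot)/\pi$. It tends to $0$ at infinity, since the numerator decays exponentially. For $a>0$, the function $h=\pi(g-a)$ satisfies
$$(\lambda-L^*)h=\mathbf 1_{\{0\}}-a\lambda\pi\le\mathbf 1_{\{0\}}.$$
The right side of (4) is strictly positive, so every component of $\{g>a\}$ contains $0$. Inequality (4) also gives $A(a)\le\kappa^{-1}W|S_a|^\eta$.

If $0<a<g(z)$, then $S_a$ contains both $0$ and $z$, so $|S_a|\ge\langle z\rangle$. By Lemma 7,
$$g(z)\le\kappa^{-1}W\int_0^{g(z)}\frac{|S_a|^\eta}{A(a)}\,da\le CW\langle z\rangle^{-(1-2/d-\eta)}.$$
Multiply by $\pi(z)\le W\langle z\rangle^\eta$, and note that $1-2/d-2\eta\ge7/30>1/5$. ∎

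Letting $\lambda\downarrow0$ in (9) proves **(b)**.

## 6. The invariance principle

The law of large numbers follows from the ergodicity of $\mathbb Q\sim\mathbb P$, since $X_n-\sum_{k<n}D(X_k)$ is a martingale with bounded increments.

Fix a unit vector $\ell$ and define
$$b=\ell\cdot(D-v),\qquad\chi=\chi_\lambda=G_\lambda b,\qquad u(x)=\ell\cdot x+\chi(x),$$
$$\Gamma(x)=\sum_y\omega(x,y)(u(y)-u(x))^2.$$
The fields $\chi$ and $\Gamma$ are stationary, and
$$|\chi|\le2/\lambda,\qquad\Gamma\le C\lambda^{-2},\qquad\mathbb E_{\mathbb Q}\chi=0,\qquad Lu=\ell\cdot v+\lambda\chi.$$
We write $\|\cdot\|_{\mathbb Q}$ and $(\cdot,\cdot)_{\mathbb Q}$ for the norm and inner product of $L^2(\mathbb Q)$, and $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$.

### Sensitivity to the environment

For two environments, with the constant $v$ held fixed,
$$(\lambda-L_\omega)(\chi^\omega-\chi^{\omega'})=(L_\omega-L_{\omega'})u^{\omega'}.$$
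By ellipticity,
$$|\chi^\omega(0)-\chi^{\omega'}(0)|\le C\sum_{z:\,\omega_z\ne\omega'_z}G^\omega_\lambda(0,z)\,\Gamma^{\omega'}(z)^{1/2}.\tag{10}$$

Let $T_z$ be the hitting time of $z$, and put $f(x)=E_x^\omega(1+\lambda)^{-T_z}$ for the walk started at $x$. Then $f\le1$, the function $f$ does not depend on $\omega_z$, and
$$G_\lambda(0,z)=\frac{f(0)}{\lambda+\sum_y\omega(z,y)(1-f(y))}.$$
So changing $\omega_z$ changes $G_\lambda(0,z)$ by a factor of at most $1/\kappa$. Exchanging $\omega$ and $\omega'$ in (10), we see that changing $\omega_z$ changes $\chi(0)$ by at most $CG^\omega_\lambda(0,z)\Gamma^\omega(z)^{1/2}$.

For finite $B\subset\mathbb Z^d$, possibly empty, (II) now gives
$$\|\chi-\mathbb E[\chi\mid\omega_B]\|_q\le C_q\|V_B^{1/2}\|_q,\qquad V_B=\sum_{z\notin B}G_\lambda(0,z)^2\,\Gamma(z).\tag{11}$$
To obtain this, apply (II) to the coordinates in $\Lambda\setminus B$, conditionally on the others. Then let $\Lambda\uparrow\mathbb Z^d$, using the uniform continuity of $\chi$ on $\Omega$.

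### The corrector is subdiffusive

Set
$$\delta=\frac1{20d},\qquad R=\lambda^{-1/(2d)},\qquad t=\lambda^{-\delta/6},\qquad B=\{z:|z|\le R\}.$$

**Proposition 11.** *Uniformly in $\lambda\in(0,1]$,*
$$\mathbb E_{\mathbb Q}\Gamma\le C,\qquad\mathbb E\Gamma\le Ct,\qquad\|\chi\|_{\mathbb Q}\le C\lambda^{-(1-\delta)/2}.$$

*Proof.* Let $J=1+\mathbb E_{\mathbb Q}\Gamma$. We first bound $\chi$ in terms of $J$, and then show that $J$ is bounded.

*Step 1.* For every $j$ we have $\mathbb E[1+\pi;\,W>t]=O(\lambda^j)$. The quantities $\chi^2$, $\Gamma$ and $V_\emptyset$ are all bounded by $C\lambda^{-4}$. Hence the event $\{W>t\}$ contributes $O(1)$ to each expectation in this step. Off that event, $t^{-1}\le\pi(0)\le t$. Using $\mathbb E_{\mathbb Q}\chi=0$, we get
$$\mathbb E\Gamma\le CtJ,\qquad\|\chi\|_{\mathbb Q}^2\le\mathbb E[\pi(\chi-\mathbb E\chi)^2]\le t\operatorname{Var}_{\mathbb P}\chi+C.\tag{12}$$

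On $\{W\le t\}$, the bound (9) gives
$$V_\emptyset\le Ct^4\sum_{z\in B}\Gamma(z)+Ct^3R^{-1/5}\,\pi(0)\,(G_\lambda\Gamma)(0).$$
By invariance of $\mathbb Q$, we have $\mathbb E_{\mathbb Q}G_\lambda\Gamma=\lambda^{-1}\mathbb E_{\mathbb Q}\Gamma$. Combining (11) for the empty set with (12) yields
$$\lambda\|\chi\|_{\mathbb Q}^2\le Ct^6\big(\lambda R^d+R^{-1/5}\big)J\le C\lambda^\delta J.\tag{13}$$

*Step 2.* Put $F(\lambda)=(b,\chi_\lambda)_{\mathbb Q}$. Since $b=(\lambda-L)\chi$ and $\mathbb Q$ is invariant,
$$F(\lambda)=\lambda\|\chi\|_{\mathbb Q}^2+\tfrac12\mathbb E_{\mathbb Q}\sum_e\omega_0(e)(\chi(e)-\chi(0))^2.$$
Thus $F\ge0$ and $J\le3+4F$.

Let $\chi^\dagger=(1+\lambda-\Pi^\dagger)^{-1}b$. Since $\Pi^\dagger$ is a contraction,
$$\lambda\|\chi^\dagger\|_{\mathbb Q}^2\le(b,\chi^\dagger)_{\mathbb Q}=F.$$
Differentiating the resolvent and using (13), we find
$$|F'(\lambda)|=|(\chi^\dagger,\chi)_{\mathbb Q}|\le(F/\lambda)^{1/2}\big(C\lambda^{\delta-1}(1+F)\big)^{1/2}\le C\lambda^{\delta/2-1}(1+F).$$
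The function $\lambda^{\delta/2-1}$ is integrable at $0$, and $F(1)\le4$. So $\log(1+F)$ is bounded on $(0,1]$, and hence so is $J$. The proposition follows from (12) and (13). ∎

**Proof of (c).** The equation $Lu=\ell\cdot v+\lambda\chi$ gives
$$\ell\cdot(X_n-nv)=M_n+\chi(0)-\chi(X_n)+\sum_{k<n}\lambda\chi(X_k),\tag{14}$$
where $M_n$ is a $P^\omega$-martingale with $M_0=0$ and increments bounded by $C/\lambda$. Take quenched expectations and set $\lambda=1/n$. Invariance of $\mathbb Q$ gives
$$\|\ell\cdot(E^\omega X_n-nv)\|_{\mathbb Q}\le3\|\chi_{1/n}\|_{\mathbb Q}\le Cn^{(1-\delta)/2}.$$
By (III), the quenched invariance principle holds $\mathbb Q$-a.s., and hence $\mathbb P$-a.s.

It remains to prove nondegeneracy. Choose a coordinate vector $e$ with $\ell\cdot e\ne0$. Ellipticity gives
$$\operatorname{Var}^\omega u(X_1)\ge\tfrac\kappa2\,(u(e)-u(-e))^2.$$
Stationarity of $\chi$ gives $\mathbb E[u(e)-u(-e)]=2\,\ell\cdot e$. By Cauchy–Schwarz,
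$$\mathbb E_{\mathbb Q}\operatorname{Var}^\omega u(X_1)\ge\frac{2\kappa(\ell\cdot e)^2}{\mathbb E\pi^{-1}}.$$
This bound is uniform in $\lambda$, so $\ell\cdot\Sigma\ell>0$. ∎

## 7. Directional behaviour

**Lemma 12.** *For every $q\ge2$, $\ \|\lambda\chi_\lambda\|_q\le C_q\lambda^\delta$.*

*Proof.* Keep $R$, $t$ and $B$ as above. From $L\chi=\lambda\chi-b$ we get
$$\sum_y\omega(x,y)(\chi(y)-\chi(x))^2=\big[-(\lambda-L)(\chi^2)-\lambda\chi^2+2b\chi\big](x).$$
Applying $G_\lambda$ shows that $G_\lambda\Gamma\le C\lambda^{-2}$ in every environment. By (9), $\lambda^2V_B\le CW^2R^{-1/5}$. So (11) gives
$$\lambda\|\chi-\mathbb E[\chi\mid\omega_B]\|_q\le C_qR^{-1/10}=C_q\lambda^\delta.$$

Let $\omega'$ be obtained from $\omega$ by independently resampling the sites in $B$. It has law $\mathbb P$ and is independent of $\omega_B$. By (10), (9) and conditional Cauchy–Schwarz,
$$|\mathbb E[\chi\mid\omega_B]-\mathbb E\chi|=\big|\mathbb E[\chi^\omega-\chi^{\omega'}\mid\omega_B]\big|\le C|B|\;\mathbb E[W^4\mid\omega_B]^{1/2}(\mathbb E\Gamma)^{1/2}.$$
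After multiplication by $\lambda$, the right side has $L^q$ norm at most $C_q(\lambda t)^{1/2}\le C_q\lambda^\delta$.

Finally, $\lambda|\mathbb E\chi|\le\lambda(\mathbb E\pi^{-1})^{1/2}\|\chi\|_{\mathbb Q}\le C\lambda^{1/2}$. Adding the three bounds proves the lemma. ∎

**Proof of (d).** Suppose $v\cdot\ell=0$. By (c), for every $a>0$, the probability that $\inf_nX_n\cdot\ell\ge-a$ is at most the probability that a nondegenerate Brownian motion stays nonnegative on $[0,1]$. That probability is zero. The same argument applies to $-\ell$.

For the second assertion, use (14) in each coordinate direction, with $\lambda=n^{-1/4}$. By Cauchy–Schwarz, Lemma 12 also holds in $L^q(\mathbb Q)$. Azuma's inequality and the invariance of $\mathbb Q$ then give, for every $q\ge2$,
$$\|X_n-nv\|_{L^q(\mathbb Q\otimes P^\omega)}\le C_q\big(n^{3/4}+n^{1-\delta/4}\big).$$
Since $\mathbb E\pi^{-1}<\infty$, the same bounds hold under the annealed law.

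If $\ell'$ is a unit vector with $v\cdot\ell'>0$, it follows that the annealed probability of $\{X_n\cdot\ell'\le0\}$ decays faster than every power of $n$. Summing over $n\ge ar$ shows that the probability of ever reaching $\{x\cdot\ell'\le-ar\}$ decays faster than every power of $r$. When $v\cdot\ell>0$, this applies to all $\ell'$ near $\ell$, and (IV) gives $(T)$. ∎

This completes the proof of Theorem 2.

## 8. Proofs of Theorem 1 and Corollary 3

**Theorem 1.** Every Dirac mass in $\mathcal M$ is regular, with $\pi\equiv1$. Any sequence of laws whose variances tend to zero has a subsequence converging to a Dirac mass. By openness, all laws of sufficiently small variance are therefore regular, and Theorem 2 applies. ∎

**Corollary 3(i).** For uniformly elliptic balanced i.i.d. environments, Guo and Tran [GT] proved that the invariant density satisfies
$$c\mathcal H^{-s}\le\pi\le C\mathcal H^{d-1}.$$
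Here $s=s(d,\kappa)$, and $\mathcal H$ is a random variable with $\mathbb E\exp(c\mathcal H^{d-1/2})<\infty$. Such laws are therefore regular, and Theorem 2 applies. ∎

**Corollary 3(ii).** Take $\kappa=1/(4d)$. For small $\varepsilon'$, all the laws indexed by $h\in[-\varepsilon',\varepsilon']^d$ lie in $\mathcal M$ and are regular. Their velocity $v(h)$ is continuous in $h$. Since
$$D\cdot e_i=\xi(e_i)-\xi(-e_i)+2h_i,$$
we have $v_i\ge0$ on the face $h_i=\varepsilon'$ and $v_i\le0$ on the face $h_i=-\varepsilon'$. The Poincaré–Miranda theorem gives a zero of $v$. ∎
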